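\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,tabularx}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ALG}{\operatorname{ALG}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\teth}{\mathsf{teth}}
\newcommand{\full}{\mathsf{full}}
\newcommand{\eps}{\varepsilon}

\title{A $(3/2+\eps)$ Guarantee for Minimum-Cost 2-Vertex-Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the minimum-cost 2-vertex-connected spanning subgraph problem (2VCSS), we seek the cheapest set of edges that keeps a graph connected after the failure of any one vertex. For general nonnegative costs, the best known approximation ratio has been $2$ since the 1990s.

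We give a deterministic polynomial-time $(3/2+\eps)$-approximation for every fixed $\eps>0$. The algorithm eliminates the edge costs one scale at a time. At each scale, a local search solves a relaxation in which a few vertices may be declared reliably connected. We then apply an idea from the work of Alimi and M\"omke on Matching Augmentation: use the exact packing dual of the residual covering problem. Where the packing is sparse, repairing the relaxed solution is cheap. Where it is dense, it separates the input into narrow regions that can be optimized exactly and passed to the next scale with only an additive loss.

The same ratio follows for minimum-cost 2-edge-connected spanning subgraphs, and hence for Forest and Matching Augmentation. The proof imports one result, Seymour's theorem on sums of circuits.
\end{abstract}

\section{Introduction}\label{sec:intro}

An instance of the \emph{minimum-cost 2-vertex-connected spanning subgraph problem} (2VCSS) consists of a 2-connected graph $G=(V,E)$ and nonnegative rational edge costs $c$. The task is to choose a cheapest $S\subseteq E$ such that $(V,S)-w$ is connected for every $w\in V$. We write $\OPT$ for the minimum cost.

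The study of approximation algorithms for this problem goes back to Frederickson and J\'aJ\'a~\cite{FJ}. Ratio $2$ can be reached through directed rooted connectivity~\cite{KR,ADNP} or through iterative rounding~\cite{FJW}. Improving it is a long-standing open problem in network design; see~\cite{GCL}. To our knowledge, no smaller ratio was known even for costs in $\{0,1\}$.

\paragraph{Main result.}
We go below $2$ without any assumption on the costs.

\begin{theorem}[main theorem]\label{thm:main}
For every fixed $\eps>0$, there is a deterministic polynomial-time algorithm that, given a 2-connected graph with nonnegative rational edge costs, returns a 2-connected spanning subgraph of cost
\[
 \ALG\le\left(\frac32+\eps\right)\OPT .
\]
\end{theorem}

A simple gadget transfers the theorem to 2-edge-connectivity; see Corollary~\ref{cor:edge}.

One step draws on the analysis of Matching Augmentation by Alimi and M\"omke~\cite{AM}. Once a depth-first search tree is fixed, their residual problem is to cover tree edges by uplinks. Its optimum equals the size of a largest packing, a set of tree edges no two of which are covered by one uplink. They use that packing to learn about the whole instance, and they account for the residual cost exactly. We apply the path case of their cover--packing argument to the cut vertices of a partial solution. A long packing shows that no edge of the current cost scale can jump far along the solution. This constrains the unknown optimum as much as it constrains the algorithm.

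\subsection{Proof architecture}

The proof has four parts. Put $\rho:=3/2+\eps$, and consider first only the edges of cost at most some threshold $t$.

\paragraph{1. Local search with anchors.}
We allow vertices to be declared \emph{anchors} at a price $\Lambda\gg t$, and we ask only that every vertex reach an anchor after any single failure. A local search distributes the cost of its solution $F$ over the vertices as prizes $\pi$. At a local optimum, every edge set $Q$ and every set $R'$ of at least three anchors satisfy
\[
 \pi\bigl(Z(Q,R')\bigr)\le\rho\,c(Q)+4\Lambda|R'|,
\]
where $Z(Q,R')$ is the set of vertices that $Q$ and $R'$ protect.

\paragraph{2. The residual packing.}
Every leaf block of $F$ contains an anchor, so its block--cut forest consists of few paths. Covering the cut vertices on such a path is an uplink problem with an exact packing dual. We use the packing to cut out \emph{chambers}. A chamber is attached to the rest of the graph only at two \emph{gates}, and $F$ spends $O_\eps(t)$ inside it. Outside the chambers, $F$ is cheap to repair.

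\paragraph{3. Exact accounting in a chamber.}
An expensive edge chosen later may or may not join the two sides of a chamber. We compute the optimal costs $\teth$ and $\full$ for the two cases. We then make $F$ free in the chamber, retain one cover $J$ of its cut vertices, and reprice that cover so that
\[
 \teth+\tilde c(J)=\full .
\]
The choice between the two cases is thus postponed at its true price.

\paragraph{4. Passing through the scales.}
After rounding, all remaining positive costs are at least $t$, and we continue with the next scale. A postponed cost can survive an unbounded number of scales, so even a small proportional loss per scale would be fatal. The exact accounting avoids such a loss, and all errors sum to $O(\eps)\OPT$.

\paragraph{Simplicity and scope.}
The algorithm uses enumeration of constant-size edge sets, connectivity tests, and interval covering. It solves no linear program, and its guarantee is against the integral optimum. The exponent of the running time grows very quickly with $1/\eps$, and we have not optimized it.

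\paragraph{Organization.}
Section~\ref{sec:related} reviews earlier work. Section~\ref{sec:compression} states the compression theorem, which describes the treatment of one scale. Sections~\ref{sec:local}--\ref{sec:chamber} develop the local search, the chambers, and the accounting, and Section~\ref{sec:compression-proof} combines them. Section~\ref{sec:main-proof} proves Theorem~\ref{thm:main}. Section~\ref{sec:edge} treats edge connectivity, and Section~\ref{sec:discussion} lists what remains open. Appendix~\ref{app:technical} computes the two chamber optima.

\section{Related work and positioning}\label{sec:related}

\paragraph{Vertex connectivity with general costs.}
Frederickson and J\'aJ\'a~\cite{FJ} obtained ratio $3$, and ratio $2$ when the zero-cost edges form a connected spanning subgraph. Khuller and Raghavachari~\cite{KR} improved the general bound to $2+1/|V|$, and Auletta et al.~\cite{ADNP} to $2$. Fleischer, Jain, and Williamson~\cite{FJW} proved ratio $2$ against the set-pairs relaxation. The integrality gap of that relaxation tends to $2$~\cite{GCL}, so it cannot serve as the benchmark for Theorem~\ref{thm:main}.

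\paragraph{Vertex connectivity with unit costs.}
When all edges cost one, Bosch-Calvo, Grandoni, and Jabal Ameli~\cite{BGJ} obtained $4/3$; see~\cite{JKN} for later work. For augmenting a connected graph by unit-cost edges, Nutov~\cite{Nutov} obtained $1.91$. This was improved to $1.892$~\cite{AHS} and then to $1.8596$~\cite{HJS}.

\paragraph{Edge connectivity.}
For the edge version, 2ECSS, ratio $2$ is due to Khuller and Vishkin~\cite{KV}. Hommelsheim and Kollenberg~\cite{HK} recently obtained $2-1/(5W+3)$ against the cut LP when all costs lie in $[1,W]$. Costs in $\{0,1\}$ give Forest Augmentation, with ratios $1.9973$~\cite{GJT} and $1.9955$~\cite{Hom}. If the free edges form a matching, $13/8$ is known against the integral optimum~\cite{GHM}, and the algorithm of Bamas, Drygala, and Svensson~\cite{BDS} achieves $59/33$ against the cut LP~\cite{AM}. For Weighted Tree Augmentation, Traub and Zenklusen~\cite{TZ} obtained $3/2+\eps$, and Cohen-Addad et al.~\cite{CDKS} obtained $1.49$. Table~\ref{tab:prior} collects the closest comparisons.

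\begin{table}[t]
\centering\small
\caption{Approximation ratios that Theorem~\ref{thm:main} and Corollary~\ref{cor:edge} improve.}
\label{tab:prior}
\begin{tabularx}{\textwidth}{@{}lXll@{}}
\toprule
Problem & Costs & Ratio & Reference\\
\midrule
2VCSS & nonnegative & $2$ & \cite{ADNP,FJW}\\
2VCSS & $\{0,1\}$, connected free subgraph & $1.8596$ & \cite{HJS}\\
2ECSS & nonnegative & $2$ & \cite{KV}\\
2ECSS & $[1,W]$ & $2-1/(5W+3)$ & \cite{HK}\\
2ECSS & $\{0,1\}$ & $1.9955$ & \cite{Hom}\\
2ECSS & $\{0,1\}$, free matching & $13/8$ & \cite{GHM}\\
\midrule
both & nonnegative & $3/2+\eps$ & this paper\\
\bottomrule
\end{tabularx}
\end{table}

\paragraph{Technical ingredients.}
Proposition~\ref{prop:packing} is the path case of the greedy cover--packing argument in~\cite[Section~3.1]{AM}. We do not use the depth-first search or the rank bound of that paper. The potential in Section~\ref{sec:local}, which charges an edge $1$ or $3/2$ times its cost according to its number of directed witnesses, is due to Traub and Zenklusen~\cite{TZ}. Cutting an augmentation instance into exactly solvable pieces follows the spirit of Adjiashvili~\cite{Adj}, and the choice of thresholds is a shifting argument as in Baker~\cite{Baker}. Our contributions are the analysis of the anchored relaxation, the chambers, and the transfer between scales.

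\section{Outside edges and the compression theorem}\label{sec:compression}

Fix $\eps\le1/10$ with $1/\eps$ an integer, and let $\rho=3/2+\eps$. The vertex set $V$ is fixed, with $n=|V|\ge3$, and we identify an edge set with the spanning graph it forms. Zero-cost edges are \emph{free}, and all other edges are \emph{links}.

A graph is \emph{solid} if it is connected, has at least two vertices, and has no cut vertex. In particular, a single edge is solid. The \emph{blocks} of a graph are its maximal solid subgraphs. Two solid graphs with two common vertices have a solid union. We often use the following \emph{rerouting principle}: if $T$ is 2-connected and, for each $w\in V$, the ends of every edge of $T-w$ are connected in $T'-w$, then $T'$ is 2-connected.

Let $H$ be a graph on $V$ with costs $c$, not necessarily connected. It represents the cheap edges of an instance. The expensive edges of a solution are represented by a set $Y$ of \emph{outside edges} on $V$, which may be parallel to edges of $H$. Define
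\[
 f_H(Y):=\min\{c(S): S\subseteq H,\ S\cup Y\text{ is 2-connected}\},
\]
with $\min\emptyset=\infty$. We use the constants
\begin{equation}\label{eq:constants}
 \eta:=\frac{\eps}{200},\qquad d:=\frac{2}{\eta^2},\qquad
 \kappa:=\frac{200\cdot2^{d-1}}{\eta^3}.
\end{equation}
For a scale $t>0$, put
\[
 \alpha:=\min_Y\bigl(f_H(Y)+\kappa t(|Y|+1)\bigr),\qquad
 \beta:=\min_Y\bigl(f_H(Y)+t(|Y|+1)\bigr).
\]
Both are finite, since $Y$ may be a spanning cycle. They occur only in the analysis.

\begin{theorem}[compression]\label{thm:compression}
Fix $W\ge1$. Given a graph $H$ with costs in $\{0\}\cup[t/W,t]$, one can compute in polynomial time a number $b\ge0$ and a spanning subgraph $H'$ with new costs $c'$ in $\{0\}\cup[t,\kappa t]$, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item Given $Y$ and $S'\subseteq H'$ with $S'\cup Y$ 2-connected, one can compute in polynomial time $S\subseteq H$ with $S\cup Y$ 2-connected and
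\[
 c(S)\le b+c'(S')+\kappa t|Y|.
\]
\item For every $Y$,
\[
 b+\rho f_{H'}(Y)\le\rho f_H(Y)+\kappa t|Y|+\eps\alpha .
\]
\item $\beta\le b+\eps\alpha$.
\item Every 2-connected spanning subgraph of $H'$ has cost $c'(H')$.
\end{enumerate}
\end{theorem}

The number $b$ is the amount spent at this scale, and $H'$ records the decisions that remain. The ratio $W$ affects only the running time. This is essential, because we will choose $W$ much larger than $\kappa$.

Sections~\ref{sec:local}--\ref{sec:compression-proof} prove the theorem. There $H$ and $t$ are fixed, and $E_0$ is the set of free edges of $H$. Table~\ref{tab:notation} lists the main notation.

\begin{table}[t]
\centering\small
\caption{Notation for one scale.}
\label{tab:notation}
\begin{tabularx}{\textwidth}{@{}lX@{}}
\toprule
Symbol & Meaning\\
\midrule
$t\ll\Lambda\ll M$ & bound on link costs, anchor price, and chamber budget\\
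$F,\ R,\ s,\ \pi$ & relaxed solution, its anchors, their number, and the vertex prizes\\
$z_i,\ \ell_i,\ \Gamma_i$ & packed cut vertices, covering links, and gates\\
$N$ & edges bought outside the chamber interiors\\
$E_X,\ F_X,\ J_X$ & edges of chamber $X$, those in $F$, and the retained cover\\
$\teth(X),\ \full(X)$ & chamber optimum with and without a bypass\\
\bottomrule
\end{tabularx}
\end{table}

\section{Local search with anchors}\label{sec:local}

For $Q\subseteq H$ and $R\subseteq V$, let $Z(Q,R)$ be the set of vertices $v$ such that, for every $w\ne v$, the graph $(Q\cup E_0)-w$ contains a path from $v$ to $R\setminus\{w\}$. We say that these vertices are \emph{protected}.

A \emph{state} consists of a set $R$ of anchors and a set $A$ of arcs, each an orientation of a link. We require that, for every $w$, every other vertex be reachable from $R\setminus\{w\}$ by a path that avoids $w$ and uses arcs of $A$ and free edges. Free edges may be used in either direction.

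Given a price $\Lambda\ge t$, the potential of a state is
\[
 \Phi:=\Lambda|R|+\sum_{e\text{ with one arc in }A}c_e
 +\frac32\sum_{e\text{ with two arcs in }A}c_e .
\]
Divide the cost of each used link equally among the heads of its arcs, and give an additional $\Lambda$ to each anchor. The total received by $v$ is its \emph{prize} $\pi(v)$. Then $\Phi\le\frac32\pi(V)$.

\begin{definition}[anchored local search]
A \emph{move} is a pair $(K,R')$ of a link set and a vertex set with $c(K)+\Lambda|R'|\le11\Lambda/\eps$. To apply it, delete all anchors in $Z(K,R')$ and all arcs with head in $Z(K,R')$. Then add $R'$ to the anchors and both orientations of each link of $K$ to the arcs. The \emph{gain} of the move is
\[
 \pi\bigl(Z(K,R')\bigr)-\tfrac32c(K)-\Lambda|R'|.
\]
The local search applies moves of gain at least $\Lambda$ until none exists.
\end{definition}

\begin{lemma}[valid moves]\label{lem:moves}
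A move produces a state and decreases $\Phi$ by at least its gain.
\end{lemma}
\begin{proof}
Fix $v\ne w$ and a path to $v$ in the old state that avoids $w$. If the path misses $Z(K,R')$, it survives. Otherwise its last vertex in $Z(K,R')$ can be reached from $R'\setminus\{w\}$ through $(K\cup E_0)-w$, and the rest of the path survives.

Deleting one of two arcs of $e$ decreases $\Phi$ by $c_e/2$. Deleting all arcs of $e$ decreases it by at least $c_e$. Hence the deletions save at least $\pi(Z(K,R'))$. The additions cost at most $\frac32c(K)+\Lambda|R'|$.
\end{proof}

\subsection{Profitable chains}

We need the following case of Seymour's sums-of-circuits theorem~\cite{Seymour}. It also follows from the cycle $4$-covers of Bermond, Jackson, and Jaeger~\cite{BJJ}.

\begin{theorem}[fractional cycle cover]\label{thm:cycles}
The cycles of a bridgeless graph can be given nonnegative weights so that the cycles through each edge have total weight one.
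\end{theorem}

\begin{lemma}[profitable chain]\label{lem:chain}
Let $L$ be a 2-connected multigraph with vertex prizes $\pi\ge0$ and edge weights $\omega$ in $[0,k)$. Suppose that $\omega(L)\ge k$ and $\pi(V(L))\ge\rho\,\omega(L)$. Then $L$ has a subgraph $P$ with two distinct vertices $x,y$ such that
\[
 k\le\omega(P)<3k,\qquad \pi(V(P))\ge\rho\,\omega(P),
\]
and, for every $w$, each vertex of $P-w$ is connected in $P-w$ to $\{x,y\}\setminus\{w\}$.
\end{lemma}
\begin{proof}
We maintain a partition of $E(L)$ into solid \emph{parts} of weight less than $k$. Initially each edge is a part. Parts created later are called \emph{merged}. A vertex that lies in some merged part is \emph{owned} by exactly one merged part containing it. The \emph{value} of a part is the total prize of the vertices it owns, minus $\rho$ times its weight. We maintain that merged parts have nonnegative value. Since $\omega(L)\ge k$, there are always at least two parts.

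Let $I$ be the bipartite incidence graph between the parts and the vertices that lie in at least two parts. An unowned vertex lies in at least two single-edge parts, so it is a node of $I$. Give it value $\pi(v)$, and give owned vertices value zero. The node values sum to $\pi(V(L))-\rho\,\omega(L)\ge0$.

The graph $I$ is connected. It is also bridgeless. Indeed, a bridge at a vertex node $v$ would split the parts into two nonempty families whose unions share only $v$, making $v$ a cut vertex of $L$. Apply Theorem~\ref{thm:cycles} to $I$. The cycles through a node have total weight half its degree. This is at least one for every node, and exactly one for a single-edge part. Only single-edge parts can have negative value. Hence some cycle
\[
 v_0,P_1,v_1,P_2,\ldots,P_r,v_r=v_0
\]
of $I$ has nonnegative total node value.

The union $P_1\cup\dots\cup P_r$ is solid: after deleting a vertex, each part remains connected, and at most one junction $v_i$ is lost. If the union has weight less than $k$, merge these parts. The new part owns the vertices owned by its constituents and all its unowned vertices, so its value is nonnegative. The number of parts decreases, and we repeat.

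Eventually the cycle has weight at least $k$. Split $P_1,\ldots,P_r$ into consecutive groups by closing a group as soon as its weight reaches $k$, and add any remainder to the last group. Each group has weight in $[k,3k)$. Count $v_i$ with the group of $P_i$. Some group $P_i,\ldots,P_j$ has nonnegative value, and its union $P$ satisfies $\pi(V(P))\ge\rho\,\omega(P)$.

If this group is the whole cycle, take any two vertices of $P$ as $x,y$. Otherwise take $x=v_{i-1}$ and $y=v_j$. The vertices $v_{i-1},\ldots,v_j$ are distinct, so after one deletion every part still reaches $x$ on its left or $y$ on its right.
\end{proof}

\begin{lemma}[local guarantee]\label{lem:local}
When the local search stops, every $Q\subseteq H$ and every $R'\subseteq V$ with $|R'|\ge3$ satisfy
\[
 \pi\bigl(Z(Q,R')\bigr)\le\rho\,c(Q)+4\Lambda|R'|.
\]
\end{lemma}
\begin{proof}
Add to $Q\cup E_0$ a cycle of artificial edges through $R'$, and let $L$ be the block containing this cycle. A vertex outside $L$ can be separated from $R'$ by one deletion, so $Z(Q,R')\subseteq V(L)$. Give artificial edges weight $2\Lambda$ and all other edges weight equal to their cost. Put $k:=3\Lambda/\eps$.

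Suppose that $\omega(L)<k$. Then the links of $L$, together with $R'$, form a move that protects $V(L)$. Its gain is less than $\Lambda$, which proves the claim.

Now let $\omega(L)\ge k$. Since $\rho\le2$, it suffices to show that $\pi(V(L))<\rho\,\omega(L)$. If this fails, take $P,x,y$ from Lemma~\ref{lem:chain}. Let $K$ consist of the links of $H$ in $P$. Let $R''$ consist of $x$, $y$, and the ends of the artificial edges of $P$. Stopping each path at its first vertex in $R''$ shows that $V(P)\subseteq Z(K,R'')$. Moreover,
\[
 c(K)+\Lambda|R''|\le\omega(P)+2\Lambda\le11\Lambda/\eps .
\]
Thus $(K,R'')$ is a move of gain at least $\eps\,\omega(P)-2\Lambda\ge\Lambda$, a contradiction.
\end{proof}

\subsection{Choosing the anchor price}

\begin{lemma}[few anchors]\label{lem:anchors}
In polynomial time one can find a price $\Lambda\in[t/\eta,\,2^{d-1}t/\eta]$ and a state at which the local search for that price stops, such that
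\[
 \Phi\le3\alpha
 \qquad\text{and}\qquad
 \Lambda|R|\le3\eta^2\alpha .
\]
\end{lemma}
\begin{proof}
Start with $R=V$ and $A=\emptyset$. For $i=1,\ldots,d$, continue the local search with price $\Lambda_i:=2^{d-i}t/\eta$. Let $\Phi_i$ and $s_i$ be the potential and the number of anchors at the end of phase $i$. A move has a bounded number of links and anchors, because links cost at least $t/W$. By Lemma~\ref{lem:moves}, at most $2^dn$ moves are applied. The running time is therefore polynomial.

Let $Y$ attain $\alpha$, and let $Q$ attain $f_H(Y)$. If $R'$ consists of the ends of $Y$ and any three vertices, then $Z(Q,R')=V$. Lemma~\ref{lem:local} gives
\[
 \Phi_1\le\tfrac32\bigl(2f_H(Y)+4\Lambda_1(2|Y|+3)\bigr)\le3\alpha .
\]
Halving the price gives $\Phi_{i+1}\le\Phi_i-\Lambda_is_i/2$, and $\Lambda_ds_d\le\Phi_d$. Hence $\sum_i\Lambda_is_i\le2\Phi_1$. The phase that minimizes $\Lambda_is_i$ has $\Lambda_is_i\le6\alpha/d=3\eta^2\alpha$.
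\end{proof}

Fix this state and its prizes, and put $s:=|R|$ and $M:=\Lambda/\eta$. By \eqref{eq:constants},
\begin{equation}\label{eq:sizes}
 t\le\eta\Lambda,\qquad \Lambda s\le3\eta^2\alpha,\qquad
 200M\le\eta\kappa t\le\eta\alpha .
\end{equation}

\section{The residual packing and its chambers}\label{sec:packing}

Let $F$ initially consist of $E_0$ and the links that have an arc in $A$. Then $Z(F,R)=V$. Every component of $F$ therefore contains an anchor, and adding at most $s$ links gives $F$ the same components as $H$.

The \emph{block--cut forest} of $F$ is the incidence graph between its blocks and its cut vertices. Every leaf block contains an anchor that is not a cut vertex. Thus the forest has at most $s$ leaves, also after further links are added. In particular, the sum of $\deg(w)-2$ over its cut-vertex nodes is at most $s$.

An edge of $H$ \emph{covers} $w$ if it is not incident with $w$ and its ends lie in different components of $F-w$. While some edge covers a vertex that lies in at least three blocks, add that edge to $F$. Each addition decreases the sum above, so there are at most $s$ additions.

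From now on $F$ is fixed. We have added at most $2s$ links, so
\begin{equation}\label{eq:F-cost}
 c(F)\le3\alpha+2st\le4\alpha .
\end{equation}

The \emph{trace} of an edge of $H$ is the sequence of blocks traversed by a path in $F$ between its ends. The edge covers exactly the cut vertices between consecutive blocks of its trace. An edge together with its trace forms a solid graph.

A \emph{bare path} is a maximal path of the block--cut forest whose internal nodes have degree two. There are at most $2s$ bare paths. Every vertex covered by an edge of $H$ is an internal node of exactly one of them.

\subsection{Exact cover and packing on a bare path}

Order the internal cut vertices of a bare path from left to right. Each edge of $H$ covers an interval of them. Let $z_1$ be the first. Given $z_i$, let $\ell_i$ be an edge covering $z_i$ whose interval extends farthest to the right, and let $z_{i+1}$ be the first cut vertex after that interval. If no edge covers $z_i$, leave $\ell_i$ undefined and let $z_{i+1}$ be the next cut vertex. Let $z_\nu$ be the last vertex produced.

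\begin{proposition}[cover and packing]\label{prop:packing}
The links $\ell_i$ cover every internal cut vertex of the bare path that some edge of $H$ covers. No edge of $H$ covers two of $z_1,\ldots,z_\nu$.
\end{proposition}
\begin{proof}
The first statement holds by construction. An edge covering $z_i$ and a later $z_j$ also covers $z_{i+1}$, contrary to the choice of $\ell_i$.
\end{proof}

For $1\le i<\nu$, \emph{slab} $i$ consists of the blocks between $z_i$ and $z_{i+1}$. Let $\mu_i$ be their total cost. For $1<i<\nu$, the \emph{gate} $\Gamma_i$ is $\ell_i$ together with its trace. If $\ell_i$ is undefined, slab $i$ is a single block, and we let $\Gamma_i$ be that block. In both cases $\Gamma_i$ is solid, it contains slab $i$, and its blocks lie in slabs $i-1$ and $i$.

\subsection{Chambers}

Call an index $i$ with $1<i<\nu$ \emph{light} if $\mu_{i-1}+\mu_i\le\Lambda$. The gate of a light index costs at most $\Lambda+t\le2\Lambda$.

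On each bare path, collect the light indices into ranges $[p,q]$ as follows. Let $p$ be the first light index not yet in a range, and let $q\ge p$ be the last light index with
\[
 \mu_p+\dots+\mu_{q-1}\le M .
\]
If the next range starts at $p'$, then $\mu_p+\dots+\mu_{p'-1}>M$. Hence the total number $g$ of ranges is at most $c(F)/M+2s$. By \eqref{eq:sizes} and \eqref{eq:F-cost},
\begin{equation}\label{eq:ranges}
 \Lambda g\le5\eta\alpha .
\end{equation}

Each range with $q\ge p+4$ defines a \emph{chamber} $X$; see Figure~\ref{fig:chamber}. It consists of the gates $\Gamma_p,\Gamma_q$ and the \emph{inner blocks} strictly between them. The inner blocks include slabs $p+1,\ldots,q-2$ and lie in slabs $p+1,\ldots,q-1$. In particular, the two gates are vertex-disjoint. The vertices of $X$ outside its gates are \emph{inner}.

Let $E_X$ be the set of edges of $H$ whose trace contains an inner block of $X$, and put $F_X:=F\cap E_X$. Then $c(F_X)\le M$. An edge in none of the sets $E_X$ is \emph{outer}. Finally, let $N$ consist of the outer edges of $F$ and all links $\ell_i$, except those with $p<i<q$ for a chamber $[p,q]$ on the same bare path.

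\begin{figure}[t]
\centering
\begin{tikzpicture}[every node/.style={font=\small}]
\draw[fill=black!12] (0,0) ellipse (1 and .5);
\draw[fill=black!12] (8,0) ellipse (1 and .5);
\node at (-.1,0) {$\Gamma_p$};
\node at (8.1,0) {$\Gamma_q$};
\foreach \x in {1.75,3.25,4.75,6.25} {\draw (\x,0) ellipse (.75 and .3);}
\foreach \x in {1,2.5,4,5.5,7} {\fill (\x,0) circle (2pt);}
\node at (1.1,-.5) {$u_0$};
\node at (2.5,-.5) {$u_1$};
\node at (6.9,-.5) {$u_r$};
\draw[dashed] (.5,.25) to[bend left=55] (1.9,.15);
\draw[dashed] (1.6,.15) to[bend left=35] (4.9,.15);
\draw[dashed] (4.6,.15) to[bend left=35] (7.5,.25);
\draw[dotted,thick] (0,-.5) to[bend right=18]
 node[below] {possible bypass} (8,-.5);
\end{tikzpicture}
\caption{A chamber. The gates are shaded, the inner blocks are white, and the dashed links form the cover $J_X$. A bypass must use an outside edge.}
\label{fig:chamber}
\end{figure}

\begin{lemma}[chamber structure]\label{lem:structure}
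\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Every edge of $H$ at an inner vertex of $X$ belongs to $E_X$. Every edge of $E_X$ has both ends in $X$. The sets $E_X$ are pairwise disjoint.
\item The set $N$ consists of outer edges and contains the gates of all chambers.
\item The ends of every outer edge lie in a common solid subgraph of $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
All blocks containing an inner vertex are inner, which gives the first claim. An edge of $E_X$ cannot cover both $z_p$ and $z_{p+1}$, or both $z_q$ and $z_{q+1}$. Its trace therefore lies in slabs $p,\ldots,q$. These slabs belong to $X$ and contain no inner block of another chamber. This proves (i).

It also shows that the only packed vertices an edge of $E_X$ can cover are $z_{p+1},\ldots,z_q$. The trace of $\ell_q$ lies in $\Gamma_q$, so $\ell_q\notin E_X$. Hence every link $\ell_i$ placed in $N$ is outer. The gates of a chamber contain no inner block of any chamber, and (ii) follows.

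For (iii), let $e$ be outer. The blocks of its trace lie in $N$. Consider a cut vertex $z$ covered by $e$. By Proposition~\ref{prop:packing}, $z$ is covered by $\ell_i$, where $z_i$ is the last packed vertex not to the right of $z$. Either $\ell_i\in N$, or $p<i<q$ for a chamber. In the second case the two blocks at $z$ are not inner, so both lie in $\Gamma_q$, and $\ell_q\in N$ covers $z$. Thus any two consecutive blocks of the trace of $e$ lie in a common solid subgraph of $N$. The union of these subgraphs is solid.
\end{proof}

\begin{lemma}[outer budget]\label{lem:outer}
Let $Q\subseteq H$ be such that $Q\cup Y$ is 2-connected, and let $Q_{\mathrm{out}}$ be its set of outer edges. Then
\[
 c(N)\le\rho\,c(Q_{\mathrm{out}})+8\Lambda|Y|+130\eta\alpha .
\]
\end{lemma}
\begin{proof}
Let $V_{\mathrm{out}}$ be the set of vertices that are not inner. An outer link with an arc in $A$ has given its entire cost to $V_{\mathrm{out}}$ as prizes. The remaining link of $N$, if any, are among the at most $2s$ links added to $F$ and the links $\ell_i$. The indices of the latter comprise at most two ends per bare path, at most $2c(F)/\Lambda$ other indices that are not light, and at most four light indices per range. Consequently,
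\[
 c(N)\le\pi(V_{\mathrm{out}})+t\bigl(6s+2c(F)/\Lambda+4g\bigr)
 \le\pi(V_{\mathrm{out}})+9\eta\alpha .
\]

Let $Q'$ consist of $Q_{\m{out}}$ and the gates of all chambers. Let $R'$ consist of the ends of $Y$, two vertices of each of these gates, and any three vertices. We claim that $V_{\mathrm{out}}\subseteq Z(Q',R')$. Given $v\in V_{\mathrm{out}}$ and $w\ne v$, follow a path in $(Q\cup Y)-w$ from $v$ toward $R'\setminus\{w\}$, stopping at the first vertex in $R'$ or in a gate. By Lemma~\ref{lem:structure}(i), this initial segment uses only outer edges. If it ends in a gate, it extends inside that solid gate to a vertex of $R'\setminus\{w\}$.

Lemma~\ref{lem:local}, \eqref{eq:sizes}, and \eqref{eq:ranges} now give
\[
\begin{aligned}
 \pi(V_{\mathrm{out}})
 &\le\rho\bigl(c(Q_{\mathrm{out}})+4\Lambda g\bigr)+4\Lambda(2|Y|+4g+3)\\
 &\le\rho\,c(Q_{\mathrm{out}})+8\Lambda|Y|+121\eta\alpha .
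\end{aligned}
\]
\end{proof}

\section{Exact accounting in a chamber}\label{sec:chamber}

Fix a chamber $X$. For $S\subseteq E_X$, let $[S]$ be the graph on the vertices of $X$ formed by $S$ and the two gates. The graph $[F_X]$ is a chain of solid graphs. Call its cut vertices $u_0,\ldots,u_r$ the \emph{joints}, where $u_0=z_{p+1}$ lies in $\Gamma_p$ and $u_r$ lies in $\Gamma_q$. An edge of $E_X$ covers $u_i$ exactly when it joins the two components of $[F_X]-u_i$.

Let $J=J_X\subseteq E_X$ be a minimum-cost set of links covering every joint that can be covered by $E_X$. This is an interval covering problem, solvable in polynomial time. By minimality, each link of $J$ covers a joint that no other link of $J$ covers, and each joint is covered at most twice. We order $J$ from left to right.

\subsection{Two optima and the new prices}

\begin{definition}[tethered set]
A set $S\subseteq E_X$ is \emph{tethered} if
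\begin{enumerate}[label=(T\arabic*)]
\item for every vertex $w$ of $X$, each component of $[S]-w$ contains a gate vertex;
\item $[S]$ is connected; and
\item for every gate vertex $w$, the graphs $[S]-w$ and $[E_X]-w$ have the same components.
\end{enumerate}
Let $\teth(X)$ be the minimum cost of a tethered set. If $[E_X]$ is 2-connected, let $\full(X)$ be the minimum cost of a set $S\subseteq E_X$ for which $[S]$ is 2-connected.
\end{definition}

\begin{lemma}[tethering]\label{lem:tether}
A set satisfying (T1) can be made tethered by adding at most three links. The set $F_X$ can be made tethered by adding at most two links of $J$, each covering $u_0$ or $u_r$.
\end{lemma}
\begin{proof}
Under (T1), the graph $[S]$ has at most two components, so one edge achieves (T2). Fix a path between the gates that meets each of them once. Since the gates are solid, the only gate vertices whose deletion can disconnect $[S]$ are the two ends of this path. Each leaves at most two components, so two more edges achieve (T3). The set $F_X$ already satisfies (T1) and (T2), and it can violate (T3) only at $u_0$ and $u_r$.
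\end{proof}

In particular, $\teth(X)\le M+2t$. Suppose that $[E_X]$ is 2-connected. Then $[F_X\cup J]$ is 2-connected, and every set admissible for $\full(X)$ is tethered and covers all joints. Hence
\begin{equation}\label{eq:full-bounds}
 \teth(X)\le\full(X),\qquad c(J)\le\full(X)\le c(J)+M .
\end{equation}
Both optima can be computed in polynomial time; see Appendix~\ref{app:technical}.

Still assuming that $[E_X]$ is 2-connected, let $e^*\in J$ cover $z_{p+2}$. Since $q\ge p+4$, the joint $u_r$ is not to the left of $z_{p+3}$. By Proposition~\ref{prop:packing}, $e^*$ covers neither $u_0$ nor $u_r$. We define prices $\tilde c$ on $J$ satisfying the exact identity
\begin{equation}\label{eq:exact}
 \teth(X)+\tilde c(J)=\full(X).
\end{equation}
If $\full(X)-\teth(X)\ge c(J)$, keep the old costs and add the difference to $e^*$. Otherwise scale all costs in $J$ down by a common factor. If $[E_X]$ is not 2-connected, simply put $\tilde c:=c$. In all cases,
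\[
 \sum_{e\in J}|\tilde c_e-c_e|\le M+2t .
\]

Define $c'$ on $J$ by rounding every prefix sum of $\tilde c$ up to a multiple of $t$. Each $c'_e$ is then a nonnegative multiple of $t$ and is at most $M+2t$. Except possibly for $e^*$, it is at most $t$. If $J'\subseteq J$ is a union of $k$ runs of consecutive links, then
\begin{equation}\label{eq:runs}
 |c'(J')-c(J')|\le M+2t+kt .
\end{equation}

\subsection{Exchanging a chamber}

\begin{lemma}[chamber exchange]\label{lem:exchange}
Let $T$ be 2-connected with $N\cup Y\subseteq T\subseteq H\cup Y$, and put $T_X:=T\cap E_X$. Let $h$ be the number of inner vertices of $X$ incident with $Y$. Call $S\subseteq E_X$ a \emph{substitute} if $(T\setminus E_X)\cup S$ is 2-connected.
\begin{enumerate}[label=(\roman*)]
\item There is $C\subseteq J$ such that $F_X\cup C$ is a substitute and
\[
 \teth(X)+c'(C)\le c(T_X)+5t+20Mh .
\]
\item If $T_X=F_X\cup C_0$ with $C_0\subseteq J$, one can find in polynomial time a substitute $S$ with
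\[
 c(S)\le\teth(X)+c'(C_0)+20Mh .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Say that $X$ is \emph{bypassed} if $T\setminus E_X$ connects its two gates. If $h=0$, then $T_X$ satisfies (T1), because a path of $T-w$ starting at an inner vertex stays in $E_X$ until it reaches a gate.

\paragraph{Case 1: $h=0$ and $X$ is bypassed.}
Every tethered set $S$ is a substitute. To check this, fix a failed vertex $w$. If $w$ is outside $X$ or in a gate, (T2) or (T3) reroutes all edges of $T_X-w$. If $w$ is inner, the bypass avoids it, so by (T1) all other vertices of $X$ remain in one component.

A cheapest tethered set proves (ii). For (i), let $C$ consist of the at most two links that tether $F_X$ in Lemma~\ref{lem:tether}. Neither is $e^*$, so $c'(C)\le2t$. The same lemma gives $\teth(X)\le c(T_X)+3t$.

\paragraph{Case 2: $h=0$ and $X$ is not bypassed.}
Here $[T_X]$ is 2-connected. Otherwise, by (T1), some $[T_X]-w$ has two components, one for each gate. A shortest path between them in $T-w$ uses no edge of $E_X$ and is a bypass.

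Thus $[E_X]$ is 2-connected. By the rerouting principle, every $S$ for which $[S]$ is 2-connected is a substitute. For (i), take $C=J$. By \eqref{eq:exact},
\[
 \teth(X)+c'(J)\le\full(X)+t\le c(T_X)+t .
\]
In (ii), $C_0$ must cover every joint, so $C_0=J$. A set attaining $\full(X)$ costs at most $\teth(X)+c'(J)$.

\paragraph{Case 3: $h\ge1$.}
Put $T^0:=(T\setminus E_X)\cup F_X$. Call a joint $u_i$ \emph{exposed} if $T^0-u_i$ does not connect the two components of $[F_X]-u_i$. The ends of an edge of $E_X-w$ are connected in $[F_X]-w$ unless $w$ is a joint covered by that edge. This has two consequences. First, $T_X$ covers every exposed joint. Second, $F_X\cup C$ is a substitute whenever $C\subseteq E_X$ covers every exposed joint.

Consider consecutive inner joints $u_i,u_{i+1}$ whose common block $B$ has no vertex incident with $Y$. In $T^0$, the only edges leaving $B$ go from $u_i$ to the left and from $u_{i+1}$ to the right. Hence each of the two joints is unexposed exactly when $T^0-V(B)$ has a path from the part of $X$ left of $B$ to the part right of $B$. They therefore have the same status. A vertex lies in at most two inner blocks, so the status changes at most $2h+2\le4h$ times along $u_0,\ldots,u_r$.

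Let $C$ be the set of links of $J$ that cover an exposed joint. Let $C^-\subseteq C$ consist of those that cover only exposed joints. Each link of $C\setminus C^-$ spans a change of status, so $|C\setminus C^-|\le8h$. Both $C$ and $C^-$ are unions of at most $5h$ runs of $J$. The set $F_X\cup C$ is a substitute.

For (i), the set $(J\setminus C^-)\cup T_X$ covers every joint that $J$ covers. Thus $c(C^-)\le c(T_X)$, and \eqref{eq:runs} gives
\[
 \teth(X)+c'(C)\le(M+2t)+c(T_X)+8ht+(M+2t+5ht)\le c(T_X)+20Mh .
\]
In (ii), $C_0$ covers all exposed joints. Each link of $C^-$ is the only link of $J$ covering one of them, so $C^-\subseteq C_0$. Therefore
\[
 c(F_X\cup C)\le M+8ht+c'(C^-)+(M+2t+5ht)\le c'(C_0)+20Mh .
\]
\end{proof}

\section{Proof of the compression theorem}\label{sec:compression-proof}

Define
\[
 H':=F\cup N\cup\bigcup_XJ_X,\qquad
 b:=c(N)+\sum_X\teth(X).
\]
The edges of $F\cup N$ get cost zero, and the links of $J_X$ get the prices $c'$ from Section~\ref{sec:chamber}. By \eqref{eq:sizes}, all new costs lie in $\{0\}\cup[t,\kappa t]$.

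We will apply Lemma~\ref{lem:exchange} to the chambers one after another. Each substitution preserves 2-connectivity and leaves the other chambers unchanged. The numbers $h$ sum to at most $2|Y|$.

\paragraph{Part (a).}
Add $F\cup N$ to $S'$, which does not change $c'(S')$. Apply Lemma~\ref{lem:exchange}(ii) to every chamber, starting from $T=S'\cup Y$. The resulting $S\subseteq H$ satisfies
\begin{equation}\label{eq:lift}
 c(S)\le b+c'(S')+40M|Y| .
\end{equation}
This proves (a), since $40M\le\kappa t$.

\paragraph{Part (b).}
Assume that $f_H(Y)$ is finite and attained by $Q$. Replace the outer edges of $Q$ by $N$. By Lemma~\ref{lem:structure}(iii), the union with $Y$ remains 2-connected. Applying Lemma~\ref{lem:exchange}(i) to every chamber gives
\[
 \sum_X\teth(X)+f_{H'}(Y)\le c(Q\setminus Q_{\mathrm{out}})+5tg+40M|Y| .
\]
Multiply by $\rho$, where $1\le\rho\le2$, and add Lemma~\ref{lem:outer}. Since $10tg\le\eta\alpha$, we obtain
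\[
 b+\rho f_{H'}(Y)\le\rho\,c(Q)+88M|Y|+131\eta\alpha ,
\]
which implies (b).

\paragraph{Part (c).}
Let $Y_0$ be a cycle of length between $3$ and $s+3$ through all anchors. Since $Z(F,R)=V$, the graph $F\cup Y_0$ is 2-connected. By \eqref{eq:lift} with $S'=F$, and by \eqref{eq:sizes},
\[
 \beta\le b+40M(s+3)+t(s+4)\le b+41Ms+164M\le b+124\eta\alpha .
\]

\paragraph{Part (d).}
Let $T\subseteq H'$ be 2-connected, and assume without loss that $F\cup N\subseteq T$. For a chamber $X$, the graph $F\setminus F_X$ separates the two gates, but it connects the ends of every edge of $H\setminus E_X$. So $X$ is not bypassed. Case~2 of Lemma~\ref{lem:exchange} shows that $J_X\subseteq T$. Hence $c'(T)=c'(H')$, and Theorem~\ref{thm:compression} is proved.

\section{Proof of the main theorem}\label{sec:main-proof}

Put $D:=\kappa/\eps$ and $B:=2^D$, so that $B\ge8\kappa$.

\paragraph{Guessing the largest links.}
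Fix an optimal solution. If it has at most $4BD$ links, enumeration finds an optimum. Otherwise guess its $4BD$ most expensive links, of total cost $c_0$. Buy them and make them free, and delete all other links costing more than the cheapest guessed one. The remaining links $O$ of the optimum are feasible for this instance, and $c_0+c(O)=\OPT$. Let $c_{\min}$ and $c_{\max}$ be the extreme positive costs that remain. Then $c_{\max}\le\OPT/(4BD)$.

\paragraph{The scales.}
The algorithm tries each $\sigma\in\{1,\ldots,D\}$. Put $t_j:=2^{jD-\sigma}c_{\min}$ for $j\ge0$, and let $m$ be the least index with $t_m\ge2c_{\max}$. The number $m$ is polynomial in the input length. For $1\le j\le m$, define
\[
 L_j:=\{e:t_{j-1}/2<c_e\le t_j/2\},\qquad
 Y_j:=O\cap\bigcup_{i>j}L_i,\qquad
 \xi:=\sum_{j=1}^mt_j(|Y_j|+1).
\]
The sets $L_j$ partition the links.

As $\sigma$ and $j\ge1$ vary, the numbers $t_j/c_{\min}$ are distinct powers of two. A link $e\in O$ lies in $Y_j$ only if $t_j<2c_e$, so the corresponding values $t_j$ sum to at most $4c_e$. Thus some $\sigma$ has $\sum_jt_j|Y_j|\le4\OPT/D$. Also, $\sum_{j=1}^mt_j\le4Bc_{\max}\le\OPT/D$. For this $\sigma$,
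\begin{equation}\label{eq:xi}
 \kappa\xi\le5\eps\OPT .
\end{equation}

\paragraph{The upward pass.}
Give each $e\in L_j$ the surcharged cost
\[
 \hat c_e:=c_e+2\kappa(t_1+\dots+t_{j-1}).
\]
Then $\hat c_e\le t_j$, and $\hat c(O)\le c(O)+2\kappa\xi$.

Let $H'_0$ consist of the free edges. For $j=1,\ldots,m$, let $H_j:=H'_{j-1}\cup L_j$. Its costs $c_j$ agree with those of $H'_{j-1}$ and with $\hat c$ on $L_j$, so they lie in $\{0\}\cup[t_j/(2B),t_j]$. Apply Theorem~\ref{thm:compression} with $t=t_j$ and $W=2B$. This yields $b_j$ and $H'_j$ with costs $c'_j$. Write $\alpha_j,\beta_j$ for the corresponding parameters.

We have $f_{H'_0}(O)=0$. Putting $Y_0:=O$ and moving $O\cap L_j$ from the outside edges into the solution gives
\begin{equation}\label{eq:step}
 f_{H_j}(Y_j)\le f_{H'_{j-1}}(Y_{j-1})+\hat c(O\cap L_j).
\end{equation}
By part~(b), all these values are finite. Since $Y_m=\emptyset$, the graph $H'_m$ is 2-connected, and part~(d) gives $f_{H'_m}(\emptyset)=c'_m(H'_m)$. Define
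\[
 U:=\sum_{j=1}^mb_j+c'_m(H'_m).
\]

\paragraph{The downward pass.}
Start with $S'_m:=H'_m$ and $A_m:=\emptyset$. For $j=m,\ldots,1$, apply part~(a) to $S'_j$ with outside edges $A_j$, obtaining $S_j\subseteq H_j$. Then put
\[
 S'_{j-1}:=S_j\cap H'_{j-1},\qquad A_{j-1}:=A_j\cup(S_j\cap L_j).
\]
The graph $S'_j\cup A_j$ is 2-connected for every $j$. Hence $A_0$, together with the free and guessed edges, is feasible. Summing the inequalities from part~(a) gives
\[
 \hat c(A_0)\le U+\kappa\sum_{j=1}^mt_j|A_j| .
\]
The surcharges on $A_0$ total $2\kappa\sum_jt_j|A_j|$. Thus $c(A_0)\le U$, and the best solution over all guesses satisfies
\begin{equation}\label{eq:alg}
 \ALG\le c_0+U .
\end{equation}

\paragraph{Summing the errors.}
Sum part~(b) with $Y=Y_j$ over all $j$, and telescope using \eqref{eq:step}:
\begin{equation}\label{eq:U}
 U\le\rho\,\hat c(O)+\kappa\xi+\eps\sum_j\alpha_j
 \le\rho\,c(O)+5\kappa\xi+\eps\sum_j\alpha_j .
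\end{equation}

It remains to bound $\sum_j\alpha_j$. For $j<m$, let $Y$ and $S\subseteq H_{j+1}$ attain $\beta_{j+1}$. Put $S':=S\cap H'_j$ and $Y':=Y\cup(S\cap L_{j+1})$. By part~(a),
\[
\begin{aligned}
 \alpha_j
 &\le f_{H_j}(Y')+\kappa t_j(|Y'|+1)\\
 &\le b_j+c'_j(S')+2\kappa t_j|S\cap L_{j+1}|+2\kappa t_j(|Y|+1)\\
 &\le b_j+c_{j+1}(S)+t_{j+1}(|Y|+1)
 =b_j+\beta_{j+1}.
\end{aligned}
\]
The last inequality uses the surcharge on $L_{j+1}$ and $B\ge2\kappa$. Part~(c) now gives
\[
 \alpha_j\le b_j+b_{j+1}+\eps\alpha_{j+1}\qquad(j<m).
\]
Part~(a) with $Y=\emptyset$ also gives $\alpha_m\le b_m+c'_m(H'_m)+\kappa t_m$. Adding these inequalities yields $(1-\eps)\sum_j\alpha_j\le2U+\kappa\xi$, and hence
\[
 \sum_j\alpha_j\le3U+2\kappa\xi .
\]
Substitute this into \eqref{eq:U} and use \eqref{eq:xi}:
\[
 (1-3\eps)U\le\rho\,c(O)+6\kappa\xi\le\rho\,c(O)+30\eps\OPT .
\]
Together with \eqref{eq:alg}, this gives
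\[
 \ALG\le\frac{3/2+31\eps}{1-3\eps}\,\OPT .
\]
There are polynomially many guesses and scales, and $W=2B$ depends only on $\eps$. Every cost created at scale $j$ is a bounded multiple of $t_j$, so encoding lengths remain polynomial. Rescaling $\eps$ proves Theorem~\ref{thm:main}.

\section{Edge connectivity and forest augmentation}\label{sec:edge}

In 2ECSS the chosen subgraph must survive the failure of any one edge, and each input edge may be bought at most once. Free edges allow us to express this requirement through vertex failures.

\begin{corollary}[2-edge-connectivity]\label{cor:edge}
For every fixed $\eps>0$, 2ECSS with nonnegative rational costs has a deterministic polynomial-time $(3/2+\eps)$-approximation. In particular, so do Forest Augmentation and Matching Augmentation.
\end{corollary}
\begin{proof}
Replace each vertex $v$ by a clique of free edges with one vertex $v_e$ for each edge $e$ at $v$. Replace $e=uv$ by the edge $u_ev_e$ of the same cost. In a feasible instance every clique has at least two vertices. For $S\subseteq E$, take the cliques together with the copies of the edges of $S$. Deleting $v_e$ from this graph leaves it connected exactly when $(V,S\setminus\{e\})$ is connected. Thus the graph is 2-connected if and only if $(V,S)$ is 2-edge-connected. Apply Theorem~\ref{thm:main}.
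\end{proof}

\section{Discussion}\label{sec:discussion}

Two features of the argument may apply to other connectivity problems.

\paragraph{Read a large packing as a decomposition.}
A packing certifies that one particular partial solution is expensive to complete. Since its defining property holds for every available edge, it also identifies narrow parts of the instance. Those are precisely the places where exact optimization is possible.

\paragraph{Postpone a decision at its exact price.}
The right way to solve a chamber depends on edges that may be far more expensive than the chamber itself. Identity~\eqref{eq:exact} stores the dependence in an ordinary 2VCSS instance. The errors at a scale are then paid for by the expensive edges and by the amounts $b_j$ actually spent.

The constant $3/2$ enters only through the potential in Section~\ref{sec:local}. We do not know whether a smaller ratio is possible for general costs, as it is for Weighted Tree Augmentation~\cite{CDKS}. The proof also gives no bound on an integrality gap. In particular, it leaves open whether the partition relaxation of Grout, Cheriyan, and Laekhanukit~\cite{GCL} has gap below $2$.

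\appendix
\section{Technical completeness: the two chamber optima}\label{app:technical}

We show how to compute sets attaining $\teth(X)$ and $\full(X)$. Both defining properties survive the addition of edges, so we always include all free edges of $E_X$. Put $k:=MW/t$, which is bounded in terms of $\eps$ and $W$.

\paragraph{The tethered optimum.}
Since $\teth(X)\le M+2t\le3M$ and each link costs at least $t/W$, an optimal tethered set has at most $3k$ links. We enumerate all such sets.

\paragraph{The full optimum.}
Suppose that $[E_X]$ is 2-connected. Call a link of $E_X$ \emph{plain} if all inner blocks in its trace consist of free edges. Consider a plain link and a failed vertex $w$ that is not one of its ends. If $w$ is not a joint covered by the link, the gates and free edges already connect its ends without $w$. If $w$ is such a joint, the link connects the two pieces of the chain adjacent to $w$. Thus all plain links covering $w$ have the same effect on the failure of $w$.

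Let $S$ attain $\full(X)$, and let $J'\subseteq S$ be an inclusion-minimal cover of the joints. Since $c(J')\ge c(J)$, inequality~\eqref{eq:full-bounds} gives $c(S\setminus J')\le M$. Hence $S\setminus J'$ has at most $k$ links. At most $k$ inner blocks contain a link. A member of $J'$ whose trace contains such a block covers one of its two joints, and each joint is covered at most twice by $J'$. So at most $4k$ links of $J'$ are not plain. Altogether, the links of $S$ consist of a set $S_0$ of size at most $5k$ and a set of plain links.

Enumerate $S_0$. For each choice, determine the vertices whose deletion disconnects the graph formed by the gates, the free edges of $E_X$, and $S_0$. Discard the choice unless all these vertices are joints that plain links can cover. Otherwise add a minimum-cost set of plain links covering them, found by interval covering. By the observation on plain links, every set produced in this way makes the chamber 2-connected, and for the correct $S_0$ it costs at most $c(S)$.

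\end{document}
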